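# Nagata compactification for Artin stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every representable, separated morphism of finite type to a quasi-compact, quasi-separated algebraic stack can be compactified. No condition is imposed on the stabilizers. In characteristic zero we prove the same for all morphisms of finite type with finite diagonal. The main step adapts Brion's construction of projective models of group actions by coinduction.

## 1. Introduction

Nagata's theorem says that a separated morphism of finite type between noetherian schemes is an open immersion followed by a proper morphism. It underlies the usual constructions of $f_!$ and $f^!$. Its absence for general algebraic stacks limits, for example, the scope of the duality theory in [Ne].

Below, "representable" means representable by algebraic spaces, and "qcqs" means quasi-compact and quasi-separated.

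**Theorem A.** *Let $S$ be a qcqs algebraic stack. Every representable, separated morphism of finite type $X\to S$ factors as an open immersion $X\to\overline X$ followed by a proper representable morphism $\overline X\to S$.*

**Theorem B.** *Let $S$ be a qcqs algebraic stack over $\mathbb Q$. Every morphism $X\to S$ of finite type with finite diagonal factors as an open immersion followed by a proper morphism with finite diagonal.*

Theorem B covers all separated morphisms of finite type in characteristic zero whose relative stabilizers are affine. That condition cannot be dropped (Remark 7.3).

**Corollary C.** *Let $G$ be a flat, finitely presented group algebraic space over a qcqs algebraic space $B$. Let $G$ act on an algebraic space $X$ that is separated and of finite type over $B$.*

1. *There is an equivariant open immersion of $X$ into an algebraic space $\overline X$ that is proper over $B$.*
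2. *If $B$ is the spectrum of a field, $G$ is smooth and $X$ is a scheme, then $\overline X$ can be chosen to be a scheme. It can be chosen normal if $X$ is normal.*

### Previous results

The theorem is due to Nagata and Deligne for schemes (see [Co]), and to Conrad, Lieblich and Olsson [CLO] for algebraic spaces.

The best results for stacks that I know are Rydh's ([R11b]; see also the summary in [Ne]). They treat representable morphisms between stacks with quasi-finite separated diagonal. They also treat strictly tame morphisms of Deligne–Mumford stacks, which includes the Deligne–Mumford case of Theorem B. All stabilizers there are finite.

For stabilizers of positive dimension, the known general results concern $[X/G]\to BG$ with $X$ a normal scheme. Sumihiro [Su] treats linear algebraic groups and certain smooth affine group schemes. Brion [Br, Thm. 2] treats smooth algebraic groups acting on normal quasi-projective varieties.

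Theorems A and B allow any qcqs base stack. It need not be a quotient stack, and its stabilizers may be non-affine or non-reduced. Corollary C(1) needs no normality and applies, for instance, to Néron models with any type of reduction. Brion's paper does not consider stacks, but Corollary C(2) answers, as a by-product, the question in its introduction.

### Method and credits

Brion sends a point $x$ of a $G$-variety to the graph of its orbit map $g\mapsto gx$. This graph is a point of a Weil restriction along a *proper* homogeneous space, and he takes the closure in a Hilbert scheme [Br, §5].

We replace the homogeneous space by a smooth presentation $P\to S$. As this is not proper, no Hilbert scheme is available. We record the graph by a divisor instead, and use a relative version of the norm argument of [Br, §2] to construct a canonical compactification. Being canonical, it descends to $S$. This compactifies a nonempty open part of $X$ (§3). A Chow lemma (§4) and an induction using Ferrand pushouts (§5) then handle all of $X$.

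The use of Ferrand pushouts in compactification problems comes from Temkin and Tyomkin [TT]. Splitting a presentation into a connected part and an étale part is Rydh's method [R11a, R16]. So is the use of root stacks in §7 [R11b]. Rydh has also announced flattening by blow-ups for arbitrary stacks (see [R24]), in a manuscript *Equivariant flatification, étalification and compactification* that I have not seen. Proposition 4.2 is a statement of that kind, and I prove it here.

## 2. Conventions and quoted results

Stacks are algebraic stacks in the sense of the Stacks Project. Closures of substacks are schematic, and "dense" means schematically dense.

An *$S$-space* is a representable, separated morphism of finite type $X\to S$. A *compactification* of $X$ is a dense open immersion into a proper $S$-space. To find one, it suffices to find a quasi-compact immersion into a proper $S$-space and take the closure.

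There is at most one morphism between two compactifications that restricts to the identity of $X$. Compactifications also pull back along flat morphisms. Descent for algebraic spaces therefore gives:

**(D)** Let $T\to S$ be a smooth cover. A compactification of $X_T$ descends to $S$ if its two pull-backs to $T\times_ST$ are locally isomorphic as compactifications.

A blow-up is *$U$-admissible* if its centre is disjoint from the open substack $U$. On a noetherian stack, a blow-up of an open substack extends to the whole stack: blow up the closure of the centre.

Besides Nagata's theorem for schemes and algebraic spaces, we use the following results.

**(F) Flattening** [RG, I, 5.7.9 and 5.7.11]. Let $\Gamma\to Y$ be a morphism of finite type of noetherian algebraic spaces that is flat over an open $U\subset Y$. Then its strict transform under some $U$-admissible blow-up is flat. If $\Gamma\to Y$ is separated and an isomorphism over $U$, the strict transform can be made an open immersion.

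**(RS) Ramanujam–Samuel** [EGA IV, 21.14.3]. Let $Q\to Y$ be smooth, with $Y$ normal and noetherian. A Weil divisor on $Q$ whose support contains no irreducible component of a fibre is Cartier.

**(Ap) Approximation** [R15, Thms. C, D], [R23]. Let $W\to S$ be a morphism of qcqs stacks. Then $W=\varprojlim W_\lambda$, with affine transition maps and $W_\lambda\to S$ finitely presented. If $W\to S$ is separated, is representable, or has quasi-finite diagonal, the same holds for $W_\lambda\to S$ for large $\lambda$. If $W\to S$ is of finite type, then $W\to W_\lambda$ is a closed immersion for large $\lambda$.

**(P) Ferrand pushouts** [AHHR, Thm. 1.8]. Let $Z\to X$ be a closed immersion and $Z\to Z'$ an affine morphism of quasi-separated stacks. The pushout $W$ exists among quasi-separated stacks, and it is geometric. This means that $Z'\to W$ is a closed immersion, $j:X\to W$ is affine, and
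$$\mathcal O_W=j_*\mathcal O_X\times_{j_*\mathcal O_Z}\mathcal O_{Z'} .$$

**($\pi_0$) Components** [LMB, 6.8], [Ro, Thm. 2.5.2]. A smooth, representable, finitely presented morphism $P\to S$ factors as $P\to S_1\to S$. The first map is smooth and surjective with geometrically connected fibres. The second is étale, representable and finitely presented.

**Reduction to finite presentation.** In either theorem, (Ap) embeds $X$ as a closed substack of a finitely presented $S$-stack satisfying the same hypotheses. By (Ap) and the limit results of [R15, App. B], that stack is pulled back from one of the same kind over a base finitely presented over $\mathbb Z$, respectively $\mathbb Q$. So we may assume that $S$ is finitely presented over $\mathbb Z$ in Theorem A, and over $\mathbb Q$ in Theorem B.

In §§3 and 4 we assume:

**(∗)** $S$ is noetherian, and there is a smooth surjection $P\to S$ with geometrically connected fibres, where $P$ is an affine scheme.

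The geometric fibres of $P\to S$ are then integral.

## 3. Generic compactification by coinduction

We begin with the norm argument. Its first step is the usual contraction of relative curves (compare [BLR, §6.7]).

**Lemma 3.1.** *Let $T$ be a noetherian affine scheme and $Q_1$ an affine $T$-scheme. Let $(z_1,\dots,z_m):Q_1\to\mathbb A^m_T$ be étale, with $m\geq1$, and suppose that its zero locus $\sigma$ maps isomorphically to $T$.*

*Let $Y$ be a normal $T$-space. Let $D$ be an effective Cartier divisor on $Y\times_TQ_1$ containing no irreducible component of a fibre over $Y$. Then some positive power of*
$$L=\mathcal O(D)|_{Y\times_T\sigma}$$
*is globally generated.*

*Proof.* We may assume that $Y$ is integral. Fix a geometric point $y$ of $Y$. By quasi-compactness, it suffices to find a section of a positive power of $L$ that does not vanish at $y$.

*Step 1: moving a multiple of $\sigma$ in a pencil.* Near $\sigma$, the fibre $D_y$ is defined by a nonzero power series $F(z_1,\dots,z_m)$. Choose positive integers $e_2\ll\dots\ll e_m$ such that $F(z,z^{e_2},\dots,z^{e_m})\ne0$. Let $C\subset Q_1$ be given by the equations $z_i=z_1^{e_i}$ for $i\geq 2$. It is a smooth affine curve over $T$, and $\sigma=\{z_1=0\}$ on $C$.

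Choose a projective compactification $\overline C$ over $T$. Then $\sigma$ is a Cartier divisor on $\overline C$. Consider the sequences
$$0\to\mathcal O((n-1)\sigma)\to\mathcal O(n\sigma)\to\mathcal O_\sigma\to0 .$$
Since $\sigma$ is affine, the maps $H^1(\mathcal O((n-1)\sigma))\to H^1(\mathcal O(n\sigma))$ are surjective. These modules are noetherian, so the maps are bijective for large $n$. For such $n$, some global section of $\mathcal O(n\sigma)$ generates it along $\sigma$. Together with the section $1$, it defines
$$h:\overline C\to\mathbb P^1_T,\qquad h^{-1}(\infty)=n\sigma .$$

By the fibrewise criterion, $h$ is flat and quasi-finite on a neighbourhood of $\sigma$ in $C$. Since $h$ is proper, there is an open $W\subset\mathbb P^1_T$ containing the section $\infty$ such that $C'=h^{-1}(W)$ lies in $C$ and is finite locally free over $W$.

Every component of a geometric fibre $C'_t$ surjects onto $W_t$, so it passes through $\sigma(t)$. As $C'_t$ is smooth, it is irreducible.

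*Step 2: taking the norm.* Take the norm of $\mathcal O(D)$ and of its canonical section along $Y\times_TC'\to Y\times_TW$. We get a line bundle $M$ with a section $\nu$. The divisor $D_y$ does not contain the irreducible curve $C'_y$. Hence $\nu$ is not identically zero on $W_y$.

We have $n\sigma=\operatorname{Spec}\mathcal O_T[z_1]/(z_1^n)$. Filtering by powers of $z_1$ gives $M|_{Y\times\infty}\cong L^n$.

Let $E$ be the closure in $\mathbb P^1_Y$ of the Weil divisor of $\nu$. On the generic fibre over $Y$, it is linearly equivalent to $r\cdot\infty$ for some $r\geq0$. Every prime divisor of $\mathbb P^1_Y$ that does not dominate $Y$ is pulled back from $Y$. Therefore
$$\mathcal O(E)\cong \mathrm{pr}^*N\otimes\mathcal O(r)$$
for a reflexive sheaf $N$ of rank one on $Y$.

The left side is invertible on $Y\times_TW$, which is faithfully flat over $Y$. So $N$ is invertible, and restriction to $\infty$ gives $N\cong L^n$. Thus $\nu$ is a binary form of degree $r$ with coefficients in $H^0(Y,L^n)$. One of its coefficients does not vanish at $y$. ∎

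**Proposition 3.2.** *Assume (∗), with $S$ finitely presented over $\mathbb Z$. Every nonempty reduced $S$-space $X$ has a nonempty open substack that admits a compactification.*

*Proof.* Shrink $X$ so that it is integral and normal. Then $X_P$ is an integral normal algebraic space.

*Step 1: the coinduced family of divisors.* Choose a nonempty affine open $A\subset X_P$ and a closed immersion $(f_1,\dots,f_N):A\to\mathbb A^N_P$. Put $Q=P\times\mathbb A^{N+1}$, with coordinates $u_0,\dots,u_N$. Then $Q\to S$ is smooth with geometrically integral fibres. Let $D\subset X\times_SQ$ be the closure of the hypersurface
$$u_0+u_1f_1+\dots+u_Nf_N=0\quad\text{in }A\times\mathbb A^{N+1}.$$
Shrink $X$, and $A$ accordingly, so that $A\to X$ is surjective and $D\to X$ is flat. We will compactify this $X$.

Let $s:\operatorname{Spec}k\to S$ be a geometric point. Each $x\in X_s(k)$ gives a nonempty open $A_x\subset P_s$ and a divisor $D_x\subset Q_s$. We claim:

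**(1)** The support $|D_x|$ determines $x$.

Indeed, suppose $|D_x|=|D_{x'}|$. Since $P_s$ is irreducible, there is a point $p\in A_x\cap A_{x'}$. Comparing the two hyperplanes over $p$ gives $f_i(x,p)=f_i(x',p)$ for all $i$. Hence $x=x'$.

When $S=BG$, the divisor $D_x$ encodes the graph of $g\mapsto f(gx)$. So $x\mapsto D_x$ is the analogue of Brion's map.

*Step 2: adapted compactifications.* Let $T$ be an algebraic space that is smooth and of finite type over $S$. For a normal compactification $Y$ of $X_T$ over $T$, let $D_Y\subset Y\times_SQ$ be the closure of $D_T$. Call $Y$ *adapted* if $D_Y$ contains no fibre of $Y\times_SQ\to Y$.

If $Y$ is adapted, then $D_Y$ is Cartier by (RS). It is then a relative Cartier divisor, hence flat over $Y$.

Conversely, suppose that $D_Y$ is flat over $Y$. If it contained a fibre, its ideal would vanish near that fibre by Nakayama's lemma. This is impossible, because $D_Y$ is nowhere dense. So $Y$ is adapted.

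A closed subspace that is flat over $Y$ is the closure of its part over $X_T$. This has two consequences.

- Adapted compactifications exist. Compactify $X_T$ by [CLO], flatten the closure of $D_T$ by (F), and normalize.
- If $g:Y'\to Y$ is a morphism of normal compactifications and $Y$ is adapted, then $Y'$ is adapted and $D_{Y'}=g^*D_Y$.

Let $Y$ be adapted, and let $C$ be a closed integral curve in a geometric fibre $Y_t$. Put
$$d(C)=\deg\mathcal O(D_Y)|_{C\times\{q\}}\qquad(q\in Q_t).$$
This does not depend on $q$, since $Q_t$ is connected. For general $q$, the curve $C\times\{q\}$ is not contained in $D_Y$. Hence $d(C)\geq0$.

If $d(C)=0$, then $C\times\{q\}$ misses $D_Y$ for general $q$. The divisor $D_Y|_{C\times Q_t}$ then does not dominate $Q_t$, so its support has the form $C\times D'$. Thus:

**(2)** If $d(C)=0$, then $|D_y|$ is independent of $y\in C$.

Call an adapted $Y$ *minimal* if $d(C)>0$ for all such curves $C$. Both properties are preserved by smooth base change on $T$.

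*Step 3: minimal compactifications are unique.* Let $Y_1$ and $Y_2$ be minimal. Let $Y_3$ be the normalization of the closure of $X_T$ in $Y_1\times_TY_2$.

A curve contracted by $Y_3\to Y_1$ has $d=0$. By minimality of $Y_2$, it is also contracted by $Y_3\to Y_2$. This is impossible, because $Y_3\to Y_1\times_TY_2$ is finite.

So $Y_3\to Y_1$ is finite and birational, hence an isomorphism. The same holds for $Y_3\to Y_2$.

*Step 4: minimal compactifications exist locally.* Smooth surjections have sections étale-locally. So $S$ is covered by smooth maps from affine schemes $T$ that admit an étale map $Q_1\to T\times_SQ$, with $Q_1$ as in Lemma 3.1.

For such a $T$, let $Y$ be adapted. Lemma 3.1 gives a morphism $Y\to\mathbb P^r_T$ that contracts exactly the curves with $d=0$. Let $\pi:Y\to Y_0$ be the first map in its Stein factorization. Then $Y_0$ is normal and proper over $T$.

Any two closed points of a geometric fibre of $\pi$ are joined by a chain of curves in that fibre. By (2), $|D_y|$ is constant on the fibre. By (1), the fibre contains at most one point of $X_T$. Such a point is open and closed in the connected fibre, so it is the whole fibre.

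It follows that $X_T$ is the preimage of an open subspace of $Y_0$ over which $\pi$ is finite, and hence an isomorphism. So $Y_0$ is a compactification of $X_T$.

The support of $D_{Y_0}$ is the image of $D_Y$. Since $|D_y|$ is constant on the fibres of $\pi$, its fibre over $\pi(y)$ is $|D_y|$. Hence $Y_0$ is adapted.

Every curve in a geometric fibre of $Y_0\to T$ is the image of a curve not contracted by $\pi$. So it has $d>0$, and $Y_0$ is minimal.

By Step 3 and (D), the minimal compactifications descend to a compactification of $X$. ∎

## 4. A Chow lemma

The next lemma constructs the Weil restriction of a closed substack. It is a case of [R16, Thm. 6.3].

**Lemma 4.1.** *Let $Y$ be a noetherian stack. Let $Q\to Y$ be smooth, representable and of finite type, with geometrically integral fibres. For every coherent ideal $I\subset\mathcal O_Q$ there is a coherent ideal $J\subset\mathcal O_Y$ such that, for every noetherian $Y'\to Y$,*
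$$I\mathcal O_{Q\times_YY'}=0\iff J\mathcal O_{Y'}=0 .$$

*Proof.* The stated property determines $J$, so the question is smooth-local on $Y$. We may assume that $Y$ is affine and that some affine étale chart of $Q$ has a section over $Y$. The infinitesimal neighbourhoods of the section are finite locally free over $Y$. Let $J$ be generated by the values on $I$ of all $\mathcal O_Y$-linear forms on their coordinate rings.

The implication $\Rightarrow$ is clear. Conversely, if $J\mathcal O_{Y'}=0$, then $I\mathcal O_{Q\times_YY'}$ vanishes near the section, by Krull's intersection theorem. So it vanishes on an open subspace that meets every fibre. This open subspace contains all associated points, because $Q\to Y$ is flat with integral fibres. ∎

**Proposition 4.2.** *Assume (∗). Let $\Gamma\to Y$ be a morphism of $S$-spaces that is an isomorphism over an open $U\subset Y$. Then there is a $U$-admissible blow-up $Y'\to Y$ such that the closure of $U$ in $\Gamma\times_YY'$ maps to $Y'$ by an open immersion.*

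*Proof.* Put $Q=Y\times_SP$, an algebraic space. By (F), there is an ideal $I\subset\mathcal O_Q$, trivial on $Q_U$, such that the strict transform of $\Gamma_Q$ is open in $\mathrm{Bl}_IQ$. After multiplying $I$ by an ideal of $Q\setminus Q_U$, we may assume that $V(I)=Q\setminus Q_U$ as sets.

Let $J$ be given by Lemma 4.1. Then $I\subset J\mathcal O_Q$, and $V(J)=Y\setminus U$ as sets. Put $Y'=\mathrm{Bl}_JY$, in which $U$ is dense, and put $Q'=Q\times_YY'$. Since $J\mathcal O_{Q'}$ is invertible, we have $I\mathcal O_{Q'}=JI'$ for an ideal $I'$.

We claim that $V(I')$ contains no fibre of $Q'\to Y'$. Suppose it contains the fibre over some point. Let $(R,\mathfrak m)$ be the local ring of a chart of $Y'$ at that point, and write $JR=(a)$. The fibre is reduced, so $I$ vanishes after base change to $R/a\mathfrak m$. Lemma 4.1 gives $a\in a\mathfrak m$. This is impossible, as $a$ is a nonzerodivisor.

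Thus $V=Q'\setminus V(I')$ is a smooth cover of $Y'$. The ideal $I\mathcal O_V$ is invertible, so $V\to Q$ lifts to $\mathrm{Bl}_IQ$.

Pull back the strict transform of $\Gamma_Q$ along this lift. We get a closed subspace of $\Gamma_V$ that contains $V_U$ and is open in $V$. As $V_U$ is dense in $V$, this subspace is the closure of $V_U$. Closures commute with smooth base change, so the proposition follows by descent. ∎

**Corollary 4.3.** *Assume (∗). Let $U$ be a dense open substack of an $S$-space $V$, and let $\overline U$ be a compactification of $U$. Then some $U$-admissible blow-up of $V$ is open in an iterated blow-up of $\overline U$. In particular, it has a compactification.*

*Proof.* Let $\Gamma$ be the closure of $U$ in $V\times_S\overline U$. Both projections are isomorphisms over $U$, and $\Gamma\to V$ is proper. By Proposition 4.2, we may blow up $\overline U$ and assume that $\Gamma$ is open in $\overline U$.

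Now apply Proposition 4.2 to $\Gamma\to V$. We get a $U$-admissible blow-up $\mathrm{Bl}_JV$ such that $\mathrm{Bl}_J\Gamma\to\mathrm{Bl}_JV$ is an open immersion. It is also proper with dense image, so it is an isomorphism. Finally, $\mathrm{Bl}_J\Gamma$ is open in a blow-up of $\overline U$. ∎

## 5. From generic to global compactification

In this section $S$ is any noetherian stack. Let $\mathcal C$ be one of two classes:

- the $S$-spaces;
- the $S$-stacks of finite type with finite diagonal over $S$.

Call $X\in\mathcal C$ *compactifiable* if it is a dense open substack of a proper member of $\mathcal C$.

**Lemma 5.1.** *Let $X\in\mathcal C$, and let $Z\subset X$ be a compactifiable closed substack. Then $X$ is a dense open substack of some $X^+\in\mathcal C$ in which the closure of $Z$ is proper over $S$.*

*Proof.* Let $\overline Z$ be a compactification of $Z$. After blowing up its boundary, we may assume that $Z\to\overline Z$ is affine. By (P), form the pushout
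$$W=X\sqcup_Z\overline Z .$$
It is a qcqs stack over $S$, usually not of finite type.

Let $j:X\to W$ be the natural map. The ideal $I$ of $\overline Z$ in $W$ is $j_*I_Z$. In particular, $I$ is a $j_*\mathcal O_X$-module and $j^{-1}(\overline Z)=Z$. Away from $\overline Z\setminus Z$, the formula in (P) reads $\mathcal O_W=j_*\mathcal O_X$. So $j$ is an open immersion with complement $\overline Z\setminus Z$.

The relative stabilizers of $W\to S$ are those of $X$ and $\overline Z$. Hence $W\to S$ has quasi-finite diagonal. It is representable if $X$ and $\overline Z$ are.

*Claim: $W\to S$ is separated.* We use the valuative criterion. Let $R$ be a valuation ring with fraction field $K$. Let $a,b:\operatorname{Spec}R\to W$ be $S$-morphisms, and let $\alpha:a_K\cong b_K$ be an isomorphism over $S$. We must extend $\alpha$ uniquely over $R$.

If the generic point maps to $\overline Z$, then $a$ and $b$ factor through $\overline Z$, which is separated over $S$.

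Otherwise $a^{-1}(X)$ and $b^{-1}(X)$ are nonempty quasi-compact opens. By symmetry we may assume that
$$a^{-1}(X)=\operatorname{Spec}R_{\mathfrak p}\subset b^{-1}(X)$$
for a prime $\mathfrak p$. Since $X$ is separated over $S$, $\alpha$ extends uniquely over $R_{\mathfrak p}$. We are done if $\mathfrak p$ is maximal. If it is not, choose a nonunit $e\in R\setminus\mathfrak p$.

Now $a^*I$ is a module over $a^*j_*\mathcal O_X=R_{\mathfrak p}$. So its image $IR\subset R$ is divisible by every element of $R\setminus\mathfrak p$. If $IR$ contained some $x\notin\mathfrak p$, we would get $1/e=x/(xe)\in R$, which is false. Hence $IR\subset\mathfrak p$.

So the common image of $\mathfrak p$ under $a$ and $b$ lies in $\overline Z$. Both maps therefore send $\operatorname{Spec}R/\mathfrak p$ into $\overline Z$. As $\overline Z$ is separated over $S$, the value of $\alpha$ over $\kappa(\mathfrak p)$ extends uniquely over $R/\mathfrak p$.

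Finally, $R=R_{\mathfrak p}\times_{\kappa(\mathfrak p)}R/\mathfrak p$. By (P), the two sections of $\operatorname{Isom}(a,b)$ glue uniquely to a section over $R$. This proves the claim.

By (Ap), $W=\varprojlim W_\lambda$ with $W_\lambda\in\mathcal C$. For large $\lambda$, the quasi-compact open $X$ is the preimage of an open $X_\lambda\subset W_\lambda$. Since $X$ is of finite type over $S$, the map $X\to X_\lambda$ is a closed immersion for large $\lambda$.

Let $X^+$ be the closure of $X$ in such a $W_\lambda$. The closure of $Z$ in $X^+$ lies in the image of the proper $S$-stack $\overline Z$. So it is proper. ∎

**Proposition 5.2.** *Suppose that certain compactifiable members of $\mathcal C$ are designated as good, and that the following hold.*

**(H1)** *Every nonempty reduced member of $\mathcal C$ has a nonempty good open substack.*

**(H2)** *Let $Y\in\mathcal C$ be reduced, and let $U\subset V\subset Y$ be opens with $U$ good and dense in $V$. Then there is a proper morphism $Y'\to Y$, with $Y'\in\mathcal C$ reduced, that is an isomorphism outside the closure of $V\setminus U$ and for which the preimage of $V$ is good.*

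*Then every $X\in\mathcal C$ is compactifiable.*

*Proof.* By noetherian induction, we may assume that $X$ is nonempty and that every closed substack other than $X$ is compactifiable. If $X$ is not reduced, apply Lemma 5.1 to $Z=X_{\rm red}$. The resulting $X^+$ is proper, and we are done.

Let $X$ be reduced. Choose a nonempty good open $U\subset X$, with reduced complement $Z$. Take $X^+$ as in Lemma 5.1. Let $V\subset X^+$ be the complement of the closure of $Z$. Then $U=V\cap X$ is dense in $V$, and the closure of $V\setminus U$ misses $X$.

Apply (H2) to $U\subset V\subset X^+$. We get $X_1\in\mathcal C$ containing $X$ as an open substack. It has a good open $U_1$ whose reduced complement $Z_1$ is proper over $S$.

Apply (H2) again, to $U_1$, with both $V$ and $Y$ equal to the closure of $U_1$ in $X_1$. We get a proper morphism $\Gamma\to X_1$ that is an isomorphism over $U_1$, where $\Gamma$ has a compactification $\overline\Gamma$.

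The preimage $E\subset\Gamma$ of $Z_1$ is proper over $S$, so it is closed in $\overline\Gamma$. Glue along the common open $U_1=\Gamma\setminus E$ to form
$$\overline X=X_1\cup_{U_1}(\overline\Gamma\setminus E).$$
The natural map $\overline\Gamma\to\overline X$ is proper, as one checks over the two open pieces. So $N=\overline\Gamma\sqcup Z_1\to\overline X$ is a proper surjection from a proper $S$-stack. Hence $\overline X\to S$ is universally closed.

The diagonal of $\overline X\to S$ is also universally closed. Indeed, its composite with the surjection $N\to\overline X$ is the proper map $N\to N\times_SN\to\overline X\times_S\overline X$.

The diagonal is separated and quasi-finite, and it is a monomorphism in the representable case. These properties can be checked on the relative inertia, hence on the two open pieces. So $\overline X$ is a proper member of $\mathcal C$ containing $X$ as an open substack. ∎

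## 6. Proof of Theorem A

Let $S$ be finitely presented over $\mathbb Z$.

First suppose that (∗) holds. Apply Proposition 5.2 to $S$-spaces, with "good" meaning compactifiable. Proposition 3.2 gives (H1). Corollary 4.3 gives (H2), after extending the blow-up from $V$ to $Y$. So the theorem holds over $S$.

In general, apply ($\pi_0$) to a presentation of $S$ by an affine scheme. We get an étale, representable, finitely presented surjection $S_1\to S$, where $S_1$ satisfies (∗). The theorem holds over $S_1$, and hence over its open substacks. It remains to descend it.

Let $X$ be an $S$-space. Choose a maximal open $U\subset S$ such that $X_U\to U$ has a compactification $\overline{X_U}$. Suppose that $U\neq S$.

Glue $\overline{X_U}$ to $X$ along $X_U$. The result is separated over $S$, because $X_U$ is closed in $X\times_S\overline{X_U}=X_U\times_U\overline{X_U}$. So we may assume that $X$ is proper over $U$.

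Let $Z$ be the reduced complement of $U$. Over some nonempty open of $Z$, the map $S_1\times_SZ\to Z$ is finite étale of constant degree $d\geq1$. Remove the rest of $Z$ from $S$. To contradict the maximality of $U$, it suffices to compactify $X$ over this new $S$.

Let $S_1^d$ be the $d$-th fibre power of $S_1$ over $S$. The tuples that lie over $Z$ and have two equal entries form a closed subset. Let $T\subset S_1^d$ be its complement. Then $T\to S$ is étale and surjective, and it is an $\mathfrak S_d$-torsor over $Z$.

Choose a compactification $Y_1$ of $X_{S_1}$. It coincides with $X_{S_1}$ over $U$. Let $Y$ be the closure of $X_T$ in
$$\mathrm{pr}_1^*Y_1\times_T\dots\times_T\mathrm{pr}_d^*Y_1 .$$

The stack $T\times_ST$ is covered by the preimage of $U$ and the open immersions $(\mathrm{id},\tau):T\to T\times_ST$, for $\tau\in\mathfrak S_d$. Over $U$, both pull-backs of $Y$ equal the pull-back of $X$. Along $(\mathrm{id},\tau)$ they are $Y$ and $\tau^*Y$, which are isomorphic by permuting the factors.

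By (D), $Y$ descends to a compactification of $X$. This is the required contradiction. ∎

## 7. Proof of Theorem B

Now $S$ is finitely presented over $\mathbb Q$, and $\mathcal C$ is the class of $S$-stacks of finite type with finite diagonal over $S$. A stack is called smooth if it is smooth over $\mathbb Q$. We use four more standard results.

- **Relative coarse spaces** [AOV, Thm. 3.1], [AV, Lem. 2.2.3]. A morphism $\Gamma\to V$ in $\mathcal C$ factors as $\Gamma\to\Gamma_c\to V$. Here $\Gamma_c$ is a $V$-space, the first map is proper, and $\mathcal O_\Gamma$ pushes forward to $\mathcal O_{\Gamma_c}$. Smooth-locally on $\Gamma_c$, we have $\Gamma=[N/G]$ with $G$ a finite group and $N\to\Gamma_c$ finite.
- **Resolution and principalization** [Ko, Thms. 3.35, 3.36]. These commute with smooth morphisms, so they apply to stacks. Let $U\subset V$ be a smooth dense open. Then $U$-admissible blow-ups make $V$ smooth and make $V\setminus U$ a union of smooth divisors $D_i$ crossing transversally.
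- **Abhyankar's lemma** [SGA 1, XIII, §5]. For such a pair, let $V^{(n)}\to V$ be the smooth stack obtained by taking the $n$-th root of each $D_i$. If $G$ is a finite group of order dividing $n$, then every $G$-torsor on $U$ extends to $V^{(n)}$.
- **Purity** [SGA 4, XVI, §3]. Let $A$ be a finite abelian group and $F$ a closed substack of a smooth stack. If $F$ has codimension at least $c$, then $\mathcal H^q_F(A)=0$ for $q<2c$. If $F$ is a smooth divisor, the only nonzero such sheaf is $\mathcal H^2_F(A)=A(-1)$. These statements are smooth-local.

Theorem A, applied over a compactification of $Y$, gives:

**(R)** If $X\to Y$ is a representable morphism in $\mathcal C$ and $Y$ is compactifiable, then $X$ is compactifiable.

We apply Proposition 5.2 with "good" meaning smooth and compactifiable.

### Verification of (H1)

We first show that compactifiability descends along a representable finite étale cover $X'\to X$ of degree $d\geq1$. Let $\overline{X'}$ be a compactification of $X'$. Let $X''\to X$ be the $\mathfrak S_d$-torsor of orderings of the fibres.

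The $d$ projections give an equivariant representable map from $X''$ to the fibre power $(\overline{X'})^d$ over $S$. So $X$ maps representably to the proper $S$-stack $[(\overline{X'})^d/\mathfrak S_d]$. By (R), $X$ is compactifiable.

Now let $X\in\mathcal C$ be nonempty and reduced. Shrink $X$ so that it is smooth and connected and its relative inertia $I_{X/S}$ is flat. Then $I_{X/S}$ is finite étale, say with geometric fibre $G$.

Replace $X$ by its finite étale cover $\operatorname{Isom}(G,I_{X/S})$. The relative inertia of this cover is the constant group $A$, where $A$ is the centre of $G$. So $X$ is now a gerbe banded by $A$ over a smooth $S$-space $U$. Let $\alpha\in H^2(U,A)$ be its class.

By Theorem A and resolution, $U$ has a smooth compactification $Y$ with transversal smooth boundary divisors $D_i$. Put $n=|A|$. We claim that $\alpha$ extends to $Y^{(n)}$.

First remove the pairwise intersections of the $D_i$, so that the boundary $D$ is smooth. The obstruction to extending $\alpha$ across $D$ lies in $H^3_D(A)=H^1(D,A(-1))$. Pull-back to the root stack acts on the sheaf $\mathcal H^2_D(A)$ as multiplication by the ramification index $n$. So it kills the obstruction.

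Thus $\alpha$ extends to the complement of a closed substack $F\subset Y^{(n)}$ of codimension at least two. By purity $H^3_F(A)=0$, so $\alpha$ extends to $Y^{(n)}$. The corresponding gerbe compactifies $X$. This proves (H1).

### Verification of (H2)

Let $U\subset V$ be a dense open. A *tower* over $(V,U)$ is a finite composite of morphisms of the following two kinds:

- a proper representable morphism that is an isomorphism over $U$, with $U$ dense in its source;
- a root stack along an effective Cartier divisor disjoint from $U$.

**Lemma 7.1.** *Let $V'\to V$ be a tower.*

1. *If $V$ is open in $Y\in\mathcal C$, then the tower extends to a proper morphism $Y'\to Y$ in $\mathcal C$ that is an isomorphism outside the closure $F$ of $V\setminus U$. In particular, $V'$ is compactifiable if $V$ is.*
2. *Let $V_1\to V$ be an isomorphism over $U$, with $U$ dense in $V_1$. Then the closure of $U$ in $V_1\times_VV'$ is a tower over $(V_1,U)$.*

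*Proof.* It suffices to treat a single step.

(1) For a step of the first kind, glue $V'$ to $Y\setminus F$ along $U$. Then compactify over $Y$ by Theorem A. For a step of the second kind, blow up the closure of the divisor in $Y$ and take the root of the exceptional divisor.

(2) This is clear for the first kind. For the second, the divisor pulls back to a Cartier divisor on $V_1$, because $U$ is dense. Root stacks are flat and commute with base change. ∎

**Lemma 7.2.** *Let $U\subset V$ be a smooth dense open. Let $\Gamma\to V$ be a proper morphism in $\mathcal C$ that is an isomorphism over $U$, with $U$ dense in $\Gamma$. Then some tower $V'\to V$ with $V'$ smooth factors through $\Gamma$.*

*Proof.* Let $\Gamma_c$ be the relative coarse space of $\Gamma$ over $V$. Let $Y\to\Gamma_c$ be a resolution of the pair $(\Gamma_c,U)$. Then $Y^{(n)}\to V$ is a tower. We show that $U\to\Gamma$ extends to a $\Gamma_c$-morphism $Y^{(n)}\to\Gamma$ for suitable $n$.

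Such an extension is unique up to unique isomorphism, since $Y^{(n)}$ is normal and $\Gamma\to\Gamma_c$ has finite diagonal. So we may work on finitely many charts of $\Gamma_c$ on which $\Gamma=[N/G]$. Take $n$ divisible by the orders of all the groups $G$ that occur.

By Abhyankar's lemma, the $G$-torsor $N_U\to U$ extends to a torsor $N'\to Y^{(n)}$. As $N'$ is normal and $N\to\Gamma_c$ is finite, the map $N'_U\to N$ extends uniquely to $N'$. The extension is equivariant by uniqueness. It defines the required morphism $Y^{(n)}\to[N/G]$. ∎

Now let $U\subset V\subset Y$ be as in (H2), and let $\overline U$ be a compactification of $U$. By Theorem A, the representable morphism $U\to V\times_S\overline U$ has a compactification $\Gamma$.

The stack $U$ is already finite over each of the opens $U\times_S\overline U$ and $V\times_SU$. Hence $\Gamma\to V$ and $\Gamma\to\overline U$ are isomorphisms over $U$. The first of these maps is proper.

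Let $\Gamma_c$ be the relative coarse space of $\Gamma$ over $\overline U$. It is compactifiable by (R). Apply Lemma 7.2 to $\Gamma\to\Gamma_c$. We get a tower $V_1\to\Gamma_c$ that factors through $\Gamma$. By Lemma 7.1(1), $V_1$ is compactifiable. The map $V_1\to V$ is proper and is an isomorphism over $U$.

Apply Lemma 7.2 to $V_1\to V$. We get a tower $V'\to V$, with $V'$ smooth, that factors through $V_1$. The graph $V'\to V_1\times_VV'$ is representable and factors through the closure of $U$. That closure is compactifiable, by the two parts of Lemma 7.1. So $V'$ is good, by (R).

Finally, extend $V'\to V$ over $Y$ by Lemma 7.1(1) and take the reduced structure. This proves (H2), and with it Theorem B. ∎

**Remark 7.3.** "Finite diagonal" cannot be replaced by "separated". Let $E$ be an elliptic curve over $\mathbb C((t))$ with non-integral $j$-invariant. Then $BE\to\operatorname{Spec}\mathbb C[[t]]$ is separated and of finite type.

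Suppose that $BE$ were open in a proper stack. After an extension of discrete valuation rings, its base point would extend to an integral point $x$, with $\operatorname{Aut}(x)$ proper. The closure of $E$ in $\operatorname{Aut}(x)$ would be a proper flat group space, hence smooth in characteristic zero. So $E$ would have potentially good reduction, which is false.

## 8. Proof of Corollary C

Part (1) is Theorem A for $[X/G]\to[B/G]$.

For (2), let $k$ be the ground field and $k_s$ its separable closure. Let $Y$ be an equivariant compactification given by (1). By Nagata's theorem, $X$ also has a compactification that is a scheme. Corollary 4.3, with $S=\operatorname{Spec}k$, then gives an $X$-admissible blow-up $\mathrm{Bl}_IY$ that is a scheme.

On $Y_{k_s}$, put
$$J=\sum_{g\in G^0(k_s)}gI,\qquad J'=\prod_{g\in G(k_s)/G^0(k_s)}gJ .$$
These ideals are Galois stable, so they descend to $Y$. They are trivial on $X$. Since $k_s$-points are dense in a smooth group, $J$ is $G^0$-stable and $J'$ is $G$-stable.

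So $\mathrm{Bl}_{J'}Y$ is an equivariant compactification of $X$. It is a blow-up of $Y'=\mathrm{Bl}_JY$. It therefore suffices to show that $Y'$ is a scheme.

Let $V\subset Y'$ be the open subspace on which $I\mathcal O_{Y'}=J\mathcal O_{Y'}$. It is open in $\mathrm{Bl}_{IJ}Y$, which is a blow-up of $\mathrm{Bl}_IY$. So $V$ is a scheme. An invertible sum of ideals is locally equal to one of its summands. Hence the $G^0(k_s)$-translates of $V_{k_s}$ cover $Y'_{k_s}$.

Let $y\in Y'$ be a closed point, and let $y_1,\dots,y_r$ be the points of $Y'_{k_s}$ above it. Some translate of $y_1$ lies in $A_{k_s}$, for an affine open $A\subset V$. By Galois conjugation, each condition $gy_i\in A_{k_s}$ defines a nonempty open subset of the irreducible group $G^0_{k_s}$. So a single translate $g^{-1}A_{k_s}$ contains all the $y_i$.

The intersection of the finitely many Galois conjugates of this translate is affine, because $Y'$ is separated. It descends to an affine open neighbourhood of $y$. Thus $Y'$ is a scheme.

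If $X$ is normal, normalize the compactification. The action lifts because $G$ is smooth. ∎

## References

EGA and SGA are cited in the usual way.

- [AHHR] J. Alper, J. Hall, D. Halpern-Leistner, D. Rydh, *Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts*, Forum Math. Sigma 12 (2024); arXiv:2205.08623.
- [AOV] D. Abramovich, M. Olsson, A. Vistoli, *Twisted stable maps to tame Artin stacks*, J. Algebraic Geom. 20 (2011).
- [AV] D. Abramovich, A. Vistoli, *Compactifying the space of stable maps*, J. Amer. Math. Soc. 15 (2002).
- [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
- [Br] M. Brion, *On models of algebraic group actions*, arXiv, February 2022.
- [CLO] B. Conrad, M. Lieblich, M. Olsson, *Nagata compactification for algebraic spaces*, J. Inst. Math. Jussieu 11 (2012).
- [Co] B. Conrad, *Deligne's notes on Nagata compactifications*, J. Ramanujan Math. Soc. 22 (2007).
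- [Ko] J. Kollár, *Lectures on Resolution of Singularities*, Princeton University Press, 2007.
- [LMB] G. Laumon, L. Moret-Bailly, *Champs algébriques*, Springer, 2000.
- [Ne] A. Neeman, *An improvement on the base-change theorem and the functor $f^!$*, arXiv:1406.7599.
- [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
- [Ro] M. Romagny, *Composantes connexes et irréductibles en familles*, Manuscripta Math. 136 (2011).
- [R11a] D. Rydh, *Étale dévissage, descent and pushouts of stacks*, J. Algebra 331 (2011).
- [R11b] D. Rydh, *Compactification of tame Deligne–Mumford stacks*, draft, 2011.
- [R15] D. Rydh, *Noetherian approximation of algebraic spaces and stacks*, J. Algebra 422 (2015).
- [R16] D. Rydh, *Approximation of sheaves on algebraic stacks*, Int. Math. Res. Not. (2016).
- [R23] D. Rydh, *Absolute noetherian approximation of algebraic stacks*, arXiv:2311.09208.
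- [R24] D. Rydh, *Functorial flatification of proper morphisms*, preprint, 2024.
- [Su] H. Sumihiro, *Equivariant completion* I, II, J. Math. Kyoto Univ. 14 (1974), 15 (1975).
- [TT] M. Temkin, I. Tyomkin, *Ferrand pushouts for algebraic spaces*, Eur. J. Math. 2 (2016); *Prüfer algebraic spaces*, Math. Z. 285 (2017).
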